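\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Depth-four identities in positive characteristic]
{The rank of depth-four identities in positive characteristic}
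\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that $k$ products, each of $s$ polynomials of degree at most $d$,
add up to zero, have no common factor, and have no vanishing proper
subsum. We prove that, over any field, their factors have transcendence
degree at most $(2d)^{O(k)}\log^4 s$. For every fixed $k$, this settles
the positive-characteristic part of a conjecture by
Beecken-Mittmann-Saxena. The proof resembles the shift-and-induct method of
Draisma's Noetherianity theorem for polynomial functors. It also yields a
Sylvester-Gallai theorem for hypersurfaces in arbitrary characteristic.
\end{abstract}

\maketitle

\section{Introduction}

The problem studied in this paper comes from algebraic
complexity theory. Dvir-Shpilka \cite{DS} discovered that a short sum of
products of linear forms can vanish in a non-trivial manner only if the
forms span a space of small dimension, and Beecken-Mittmann-Saxena
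\cite{BMS} conjectured the same for polynomials of higher degree, with
transcendence degree in the place of dimension. Several cases have since
been proved in characteristic zero \cite{PS,GOS,GOSSS}, using
Sylvester-Gallai theorems that are false in positive characteristic.
Our argument has a parallel in Draisma's proof \cite{Draisma} that polynomial functors are
topologically Noetherian. That proof works in every characteristic. It
rests on the observation that a shift leaves top-degree parts unchanged,
so that these parts can be removed one after another. A similar step helps to
bound the rank of identities over an arbitrary field.

\subsection{Identities and their rank}

Let $K$ be a field and let $k,s\geq 2$ and $d\geq 1$ be integers. A
{\em $(k,s,d)$-identity} is an equation
\[ T_1+\cdots+T_k=0, \qquad T_i=f_{i1}\cdots f_{is}, \]
where the $f_{ij}\in K[x_1,\ldots,x_n]$ have degree at most $d$. In the
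language of circuits, this is a depth-four identity with top fan-in $k$
and bottom fan-in $d$. It is {\em simple} if $T_1,\ldots,T_k$ have no
common non-constant factor, and {\em minimal} if $\sum_{i\in I}T_i\neq 0$
for every non-empty proper subset $I$ of $[k]:=\{1,\ldots,k\}$. Its
{\em rank} is the transcendence degree over $K$ of the set of all
$f_{ij}$.

The rank is trivially at most $ks$. According to \cite[Conjecture
28]{BMS}, the rank of a simple and minimal identity should be bounded by
a polynomial in $k$ and $d$ in characteristic zero, and by a polynomial
in $k$, $d$ and $\log s$ in positive characteristic. Throughout, $\log$
is the logarithm to base $2$.

\subsection{The main theorem}

\begin{theorem} \label{thm:Main}
There is an absolute constant $c$ such that, over any field, every simple
and minimal $(k,s,d)$-identity has rank at most $(2d)^{ck}\log^4 s$.
\end{theorem}

For each fixed $k$ this is a polynomial in $d$ and $\log s$, as
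conjectured in positive characteristic. To our knowledge, no bound
sublinear in $s$ has appeared in positive characteristic for any
$k\geq 3$ and $d\geq 2$, not even for three products of quadrics.

\begin{remark}
Our bound is exponential in $k$, so we do not obtain the conjectured
dependence on that parameter. The dependence on $s$ is optimal up to the
exponent $4$; see Example~\ref{ex:Running}.
\end{remark}

\subsection{The linear span of the factors}

The papers \cite{GOS,GOSSS} measure an identity by the dimension of the
linear span of its factors. For fixed $k$ and $d$, this dimension is
polylogarithmic as well.

\begin{corollary}
The $f_{ij}$ in a simple and minimal $(k,s,d)$-identity span a vector
space of dimension at most $(1+(2d)^{ck}\log^4 s)^d$.
\end{corollary}

\begin{proof}
We use a faithful homomorphism in the sense of \cite{BMS}. We may take
$K$ algebraically closed. If the rank is $r$, then the general fibres of
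the map $(f_{ij})_{ij}$ have codimension $r$, so this map is generically
finite on a suitable affine subspace of dimension $r$. Restriction to
that subspace preserves the transcendence degree of the domain generated
by the $f_{ij}$, and is therefore injective on it. Hence the span of the
$f_{ij}$ has dimension at most $\binom{r+d}{d}\leq(1+r)^d$.
\end{proof}

\subsection{Sylvester-Gallai theorems for hypersurfaces}

Our proof also applies to arrangements of hypersurfaces that do not come
from an identity.

\begin{theorem} \label{thm:SG}
There is an absolute constant $c$ with the following property. Let $K$ be
algebraically closed, let $k\geq 2$, and consider $N\geq 2$ distinct
irreducible hypersurfaces of degree at most $d$ in $\Aff^n$. If their
equations have transcendence degree greater than $(2d)^{ck}\log^4 N$,
then there are irreducible closed subvarieties
$Z_1\supset\cdots\supset Z_k$ of $\Aff^n$ such that each $Z_l$ has
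codimension $l$ and is contained in exactly $l$ of the hypersurfaces.
\end{theorem}

For instance, take $k=2$, and suppose that the intersection of any two of
the hypersurfaces is covered by the remaining ones. Then the
transcendence degree is at most $(2d)^{2c}\log^4 N$. In characteristic
$p$, the hyperplanes defined over $\FF_p$ show that a logarithm is needed.

\subsection{Related work}

For $d=1$, the first rank bound is in \cite{DS}, and Saxena-Seshadhri
\cite{SS} prove the bound $O(k^2\log s)$ over any field. Gupta
\cite{Gupta} proposed to treat higher $d$ via non-linear Sylvester-Gallai
theorems. In characteristic zero, this programme has produced such
theorems \cite{OS,GOS}, as well as rank bounds independent of $s$ for
$(k,d)=(3,2)$ by Peleg-Shpilka \cite{PS}, for $k=3$ by
Garg-Oliveira-Sengupta \cite{GOS}, and for $d=2$ by
Garg-Oliveira-Sengupta-Shalmon-Shpilka \cite{GOSSS}. These are the
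closest predecessors of Theorem~\ref{thm:Main}. Rank bounds were
introduced for the purpose of identity testing. Algorithms for that
problem which bypass rank bounds are due to Dutta-Dwivedi-Saxena
\cite{DDS} and, for $k=3$ with one squarefree term over any field, to
Guo-Wang \cite{GW}. The origins of the individual steps in our argument
are discussed in \S\ref{ssec:Comments}.

\section{Proof of the main theorem}

\subsection{Overview of the proof}

We shift the origin to a general point and look for a large cone $X$ on
which all irreducible factors are constant. Such a cone lies in a general
fibre of the map defined by the factors, so its codimension bounds the
rank. The cone is found by two nested inductions.

In the {\em outer induction} we shrink $X$ so as to remove the top-degree
parts of many factors at once. We measure the cost by the dimension of
the variety of polynomial curves in $X$. By \S\ref{ssec:Top}, it suffices
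to find a large family of such curves on which many factors either vanish
identically or have few roots. These curves need not pass through the
origin, because only top-degree parts matter.

The {\em inner induction} produces that family. We move the curves into
the intersection of a few of the hypersurfaces defined by the factors.
On this intersection, the identity forces other factors to share their
zeroes (\S\ref{ssec:Flags}). We show that, for a good choice of
hypersurfaces, many roots on the generic curve then have to merge or go
to infinity. An entropy function (\S\ref{ssec:Roots}) bounds how often
this can happen. The main difficulty, dealt with in \S\ref{ssec:Proof},
is to rule out that the shared zeroes are accounted for by roots that had
merged already.

\begin{example} \label{ex:Running}
Identities of logarithmic rank go back to Kayal-Saxena \cite{KS}. Here is
a quadratic version, which will be our running example. In characteristic
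$p$, the polynomial
\[ L(u):=\prod_{a\in\FF_p^r}(u+a_1w_1+\cdots+a_rw_r) \]
is additive in $u$, so that $L(u)+L(v)-L(u+v)=0$. Substitute
\[ u=y_1u'+y_2u'',\qquad v=y_1v'+y_2v'',\qquad w_i=y_1w_i'+y_2w_i'', \]
where all symbols on the right are independent variables. The result is a
simple and minimal $(3,p^r,2)$-identity of rank $r+2$. All factors vanish
where $y_1=y_2=0$. So a large common zero set does not bound the rank,
and this is why we shift. \hfill $\clubsuit$
\end{example}

\subsection{The shift} \label{ssec:Shift}

Simplicity, minimality and rank are unaffected by extending the field, so
from now on $K$ is algebraically closed. We write $\VV(\cdot)$ for zero
sets in $\Aff^n$. A {\em prime divisor} of an irreducible variety is an
irreducible closed subset of codimension one.

Let $\cP$ be a set of $N\geq 1$ pairwise non-proportional irreducible
polynomials of degree at most $d$, and let $\rho\geq 1$ be its
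transcendence degree. For Theorem~\ref{thm:SG}, $\cP$ consists of the
equations of the hypersurfaces. For Theorem~\ref{thm:Main}, it consists
of the irreducible factors of the $T_i$, so that $N\leq kds$ and the rank
is at most $\rho$. (If all $T_i$ are constant, there is nothing to prove.)

Let $\pi:\Aff^n\to\Aff^N$ be the map whose components are the members of
$\cP$. Choose a point at which the fibre of $\pi$ has dimension $n-\rho$,
at which no member of $\cP$ vanishes, and, in the case of an identity, at
which no non-empty proper subsum of the $T_i$ vanishes. Each condition
holds on a dense open set. We translate this point to the origin. By
cutting with $n-\rho$ general hyperplanes through $0$, we find a linear
subspace $U$ of dimension $\rho$ such that $0$ is an isolated point of
$U\cap\pi^{-1}(\pi(0))$.

A {\em cone} is a non-empty closed subset $X\subseteq U$ that is stable
under scalar multiplication. Write each $P\in\cP$ as a sum
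$P_0+\cdots+P_d$ of homogeneous parts, note that $P_0\neq 0$, and set
\[ \deg_X P:=\max\{a \mid P_a \text{ does not vanish identically on }
X\}. \]
We call $P$ {\em live} on $X$ if $\deg_X P>0$. Otherwise, $P$ is a
non-zero constant on $X$. If no member of $\cP$ is live on $X$, then
$X\subseteq\pi^{-1}(\pi(0))$, and hence $X=\{0\}$.

\begin{example}
In Example~\ref{ex:Running}, the shift gives each factor a linear and a
constant term, while its quadratic part still lies in the ideal
$(y_1,y_2)$. So on the cone defined in $U$ by $y_1=y_2=0$, all $3p^r$
factors have degree at most one. \hfill $\clubsuit$
\end{example}

\subsection{Pools and flags} \label{ssec:Flags}

We isolate the hypothesis that our two theorems have in common. A
{\em rule} assigns to each finite sequence $B_1,\ldots,B_j$ in $\cP$,
including the empty one, a subset $\cA(B_1,\ldots,B_j)$ of $\cP$. We
require that $\cA(B_1,\ldots,B_j)\subseteq\cA(B_1,\ldots,B_{j-1})$ and
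that the rule takes at most $2^k$ distinct values.

Given a cone $X$, let $\cQ(B_1,\ldots,B_j)$ be the set of members of
$\cA(B_1,\ldots,B_j)$ that are live on $X$. The non-empty sets of this
form are the {\em pools} of $X$; there are at most $2^k$ of them. An
{\em $X$-flag} of length $j\geq 0$ consists of $B_1,\ldots,B_j\in\cP$ and
varieties $\Aff^n=Z_0\supset Z_1\supset\cdots\supset Z_j$ such that $Z_j$
meets $X$ and, for $l=1,\ldots,j$,
\begin{enumerate}
\item $Z_l$ is a prime divisor of $Z_{l-1}$; and
\item $B_l$ is the unique member of $\cQ(B_1,\ldots,B_{l-1})$ that
vanishes on $Z_l$ but not on $Z_{l-1}$.
\end{enumerate}
Here and below, ``vanishes on'' means ``vanishes identically on''. The
rule is {\em good} if, whenever some member of $\cP$ is live on a cone
$X$, every $X$-flag has length $j<k$ and satisfies
$\cQ(B_1,\ldots,B_j)\neq\emptyset$.

\begin{lemma} \label{lm:Rule}
The set of irreducible factors of a simple and minimal identity with $k$
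terms admits a good rule.
\end{lemma}

\begin{proof}
Given $B_1,\ldots,B_j$, set $I_0:=[k]$, and let $I_l$ be the set of those
$i\in I_{l-1}$ for which the multiplicity of $B_l$ in $T_i$ is smallest.
Let $\cA(B_1,\ldots,B_j)$ consist of the $P\in\cP$ whose multiplicity in
$T_i$ is not the same for all $i\in I_j$. This is a rule, and by
simplicity it assigns $\cP$ to the empty sequence.

Consider an $X$-flag of length $j$. Then
$I_0\supsetneq\cdots\supsetneq I_j\neq\emptyset$, so $j<k$. Let $G_l$ be
a greatest common divisor of the $T_i$ with $i\in I_l$. We claim that
$F_l:=\sum_{i\in I_l}T_i/G_l$ vanishes on $Z_l$. For $l=0$ this is the
identity. For $l>0$, the terms of $F_{l-1}$ with $i\notin I_l$ are
divisible by $B_l$, so $(G_l/G_{l-1})F_l$ vanishes on $Z_l$. Every
irreducible factor $P\in\cP$ of $G_l/G_{l-1}$ lies in
$\cA(B_1,\ldots,B_{l-1})$ and differs from $B_l$. It also differs from
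$B_1,\ldots,B_{l-1}$, whose multiplicities are constant on $I_{l-1}$. If
$P$ is live, then condition (2) shows successively that $P$ vanishes on
none of $Z_1,\ldots,Z_l$. If $P$ is not live, then it does not vanish on
$Z_l$ because $Z_l$ meets $X$. As $Z_l$ is irreducible, the claim follows.

Now suppose that $\cQ(B_1,\ldots,B_j)=\emptyset$. Then each $T_i/G_j$
with $i\in I_j$ is constant on $X$. Since $F_j$ vanishes on the non-empty
set $Z_j\cap X$, we have $F_j(0)=0$, and so $\sum_{i\in I_j}T_i(0)=0$. By
the choice of origin, $I_j=[k]$. Hence $j=0$, and no member of $\cP$ is
live.
\end{proof}

We will use B\'ezout's inequality in the following form \cite{Heintz}: if
$Z\subseteq\Aff^n$ is irreducible and $g_1,\ldots,g_e$ have degree at
most $d$, then the degrees of the irreducible components of
$Z\cap\VV(g_1,\ldots,g_e)$ add up to at most $d^e\deg Z$. In an $X$-flag
we thus have $\deg Z_l\leq d^l$. So for $l<k$ and $A,C\in\cP$,
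\begin{equation} \label{eq:Bezout}
Z_l\cap\VV(C) \text{ and } Z_{l-1}\cap\VV(A,C) \text{ each have at most }
d^k \text{ components,}
\end{equation}
where $l\geq 1$ in the second case.

\subsection{Families of curves} \label{ssec:Curves}

Set $h:=\rho$. A {\em curve} is a polynomial map $\gamma:\Aff^1\to U$ of
degree at most $h$ in the coordinate $t$; constant maps are allowed. The
curves form a vector space of dimension $\rho(h+1)$. For a cone $X$, let
$\cC(X)$ be the closed subset of curves with image in $X$.

A {\em family} is an irreducible closed set of curves that is stable
under all substitutions $t\mapsto at+b$ with $a,b\in K$. Taking $a=0$, we
see that a family contains the constant curve at every point of each of
its curves. The irreducible components of a closed set stable under these
substitutions are families, because the substitutions form an irreducible
variety containing the identity. This applies to $\cC(X)$. For a family
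$Y$ and $P\in\cP$, it also applies to the sets
\[ \{\gamma\in Y\mid P\circ\gamma=0\}\quad\text{and}\quad
\{\gamma\in Y\mid P\circ\gamma\text{ is constant}\}. \]
Since $P\circ\gamma$ has degree at most $dh$, all components of these two
sets have codimension at most $dh+1$ in $Y$.

\subsection{Removing top-degree parts} \label{ssec:Top}

For an integer $m\geq 0$, let $E_m$ be the set of polynomials in $t$ of
degree at most $dh$ that are zero or have at most $m$ distinct roots. It
is the union of the affine cones over the images of the finitely many
morphisms
\[ (\PP^1)^m\to\PP(K[t]_{\leq dh}),\quad
((\alpha_i:\beta_i))_i\mapsto\prod_i(\alpha_it-\beta_i)^{e_i},
\qquad e_i\geq 0,\ \sum_i e_i\leq dh. \]
Hence $E_m$ is closed, and its points over any algebraically closed
extension of $K$ have the same description.

\begin{lemma} \label{lm:Top}
Let $X$ be a cone, $Y\subseteq\cC(X)$ a family, and $\cS\subseteq\cP$ a
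set of polynomials live on $X$ such that $P\circ\gamma\in E_m$ for all
$P\in\cS$ and $\gamma\in Y$. Then there is a cone $X'\subseteq X$ with
$\deg_{X'}P<\deg_XP$ for all $P\in\cS$ and
\[ \dim\cC(X')\geq\dim Y-(m+1)\rho. \]
\end{lemma}

\begin{proof}
Let $X'$ be the common zero set in $X$ of the forms $P_{\deg_XP}$ with
$P\in\cS$. This is a cone on which the degrees drop as required.

Let $\Gamma\subseteq\Aff^1\times\cC(X)$ be the closure of
$\{(\lambda,\lambda\gamma)\mid\lambda\neq 0,\ \gamma\in Y\}$. It is
irreducible of dimension $\dim Y+1$ and contains $(0,0)$. Let $P\in\cS$
and $a:=\deg_XP$. For $(\lambda,\delta)=(\lambda,\lambda\gamma)$ as above
we have
\[ \sum_{b\leq a}\lambda^{a-b}\,P_b\circ\delta=\lambda^a\,P\circ\gamma
\in E_m. \]
So the left-hand side lies in $E_m$ on all of $\Gamma$. In particular,
$P_a\circ\delta\in E_m$ whenever $(0,\delta)\in\Gamma$.

Pick distinct $t_0,\ldots,t_m\in K$ and impose on $\Gamma$ the
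$1+(m+1)\rho$ linear equations $\lambda=0$ and
$\delta(t_0)=\cdots=\delta(t_m)=0$. The solution set contains $(0,0)$, so
it has dimension at least $\dim Y-(m+1)\rho$. For each solution, since
$a>0$, the polynomial $P_a\circ\delta$ vanishes at $t_0,\ldots,t_m$ and is
therefore zero. Thus $\delta\in\cC(X')$.
\end{proof}

\subsection{Roots and their entropy} \label{ssec:Roots}

For a family $Y$, let $\Omega_Y$ be an algebraic closure of $K(Y)$ and
let $\gamma_Y\in\Omega_Y[t]^n$ be the generic curve of $Y$. Set
$\cN(Y):=\{P\in\cP\mid P\circ\gamma_Y=0\}$. For $\cR\subseteq\cP$ and
$\tau\in\Omega_Y$, define
\[ \cR_\tau:=\{P\in\cR\setminus\cN(Y)\mid P(\gamma_Y(\tau))=0\}. \]
A pair $(P,\tau)$ with $P\in\cR_\tau$ is an {\em $\cR$-incidence} of $Y$.
Each $P$ occurs in at most $dh$ incidences. Put $\Lambda:=2+\log(dN)$ and
$\varphi(\sigma):=\sigma(2\Lambda-\log\sigma)$, with $\varphi(0):=0$. The
function $\varphi$ is increasing on $[0,N]$. We define
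\[ M_\cR(Y):=\sum_\tau|\cR_\tau|\quad\text{and}\quad
\Phi_\cR(Y):=\sum_\tau\varphi(|\cR_\tau|), \]
and note that
\begin{equation} \label{eq:Phi}
\Lambda M_\cR(Y)\leq\Phi_\cR(Y)\leq 2\Lambda M_\cR(Y).
\end{equation}

Let $Y'\subseteq Y$ be a subfamily. By the extension theorem for places,
the homomorphism $K[Y]\to K[Y']\subseteq\Omega_{Y'}$ extends to a place
$\Omega_Y\to\Omega_{Y'}\cup\{\infty\}$. If $P\notin\cN(Y')$, then
$P\circ\gamma_Y$ has non-zero reduction $P\circ\gamma_{Y'}$, so over the
valuation ring it is a unit times a product of primitive linear factors.
Hence for each $\cR$-incidence $(P,\tau')$ of $Y'$ we can choose a
{\em lift}: a root $\tau$ of $P\circ\gamma_Y$ that the place maps to
$\tau'$. Partition each non-empty $\cR_{\tau'}$ into {\em parts}
according to the chosen lifts, and designate one part of largest size as
the {\em major part}. An incidence $(P,\tau')$ is {\em minor} if $P$ is
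not in the major part of $\cR_{\tau'}$.

\begin{lemma} \label{lm:Entropy}
Let $Y$ be a family and $\cR\subseteq\cP$.
\begin{enumerate}
\item For each subfamily $Y'$, the difference
$\Phi_\cR(Y)-\Phi_\cR(Y')$ is at least the number of minor
$\cR$-incidences of $Y'$. In particular, it is non-negative.
\item For each $P\in\cP\setminus\cN(Y)$ there is a subfamily $Y'$ of
codimension at most $dh+1$ with
$\Phi_\cR(Y)-\Phi_\cR(Y')\geq\Lambda\sum_\tau|\cR_\tau|$, where $\tau$
runs through the distinct roots of $P\circ\gamma_Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
A part with lift $\tau$ is contained in $\cR_\tau$, and each $\tau$ is
the lift of at most one part, since it determines $\tau'$. Moreover, if
$\cR_{\tau'}$ has size $\sigma$ and parts of sizes
$\sigma_1,\sigma_2,\ldots$, then
\[ \sum_i\varphi(\sigma_i)-\varphi(\sigma)
=\sum_i\sigma_i\log(\sigma/\sigma_i), \]
and all parts except possibly the major one have $\sigma_i\leq\sigma/2$.
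Therefore $\Phi_\cR(Y)-\Phi_\cR(Y')$ is at least the number of minor
incidences plus the sum of $\varphi(|\cR_\tau|)$ over all $\tau$ that are
not lifts. This proves (1).

For (2), $Y$ contains a constant curve at a point where $P\neq 0$. Let
$Y'$ be a component of $\{\gamma\in Y\mid P\circ\gamma\text{ is
constant}\}$ containing that curve. Then $P\circ\gamma_{Y'}$ is a
non-zero constant. So the place sends all roots of $P\circ\gamma_Y$ to
$\infty$, and none of them is a lift.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:Main} and~\ref{thm:SG}}
\label{ssec:Proof}

Both theorems are consequences of the next statement.

\begin{proposition} \label{prop:Main}
If $\cP$ admits a good rule, then $\rho\leq(2d)^{c_0k}\Lambda^4$ for an
absolute constant $c_0$.
\end{proposition}

Indeed, Theorem~\ref{thm:Main} follows from Lemma~\ref{lm:Rule} and the
inequality $\Lambda\leq(3+\log(kd^2))\log s$. For Theorem~\ref{thm:SG},
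take the rule with constant value $\cP$. In an $X$-flag for this rule,
the members of $\cP$ that vanish on $Z_l$ are exactly $B_1,\ldots,B_l$,
since polynomials that are not live have no zeroes on $X$. So if no chain
as in the theorem exists, then the rule is good. We conclude using
$\Lambda\leq(3+\log d)\log N$.

To prove the proposition, fix a good rule and set
\[ \kappa:=2^{k+3}d\Lambda,\qquad
\eps:=\frac{1}{2^{k+14}k^2d^{2k+1}\kappa},\qquad
\theta:=\frac{\eps}{48k}. \]
Let $X$ be a cone on which some member of $\cP$ is live. We call a family
$Y\subseteq\cC(X)$ {\em terminal} if some pool $\cR$ of $X$ satisfies
\[ \text{(A)}\quad M_\cR(Y)<h|\cR|/\kappa \qquad\text{or}\qquad
\text{(B)}\quad|\cR\cap\cN(Y)|\geq\eps|\cR|. \]

\begin{lemma} \label{lm:Step}
Every family $Y\subseteq\cC(X)$ has a subfamily $Y'$ of codimension at
most $k(dh+1)$ that is terminal or satisfies
$\Phi_\cR(Y')\leq(1-\theta)\Phi_\cR(Y)$ for some pool $\cR$ of $X$.
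\end{lemma}

We postpone the proof of the lemma and first carry out the two inductions.

\begin{proof}[Proof of Proposition~\ref{prop:Main}]
For the inner induction, start with a component of $\cC(X)$ of maximal
dimension, and apply Lemma~\ref{lm:Step} until the family is terminal. By
Lemma~\ref{lm:Entropy}, no $\Phi_\cR$ ever increases. By \eqref{eq:Phi},
as long as the family $Y$ is not terminal, every pool satisfies
\[ \Lambda h|\cR|/\kappa\leq\Phi_\cR(Y)\leq 2\Lambda dh|\cR|. \]
So we reach a terminal family $Y$ after at most
$q:=1+2^k\theta^{-1}\ln(2d\kappa)$ steps, and
$\dim Y\geq\dim\cC(X)-2qkdh$.

Let $\cR$ be a pool witnessing that $Y$ is terminal. In case (A), put
$m:=\lfloor 2h/\kappa\rfloor$. At least half of the members $P$ of $\cR$
occur in at most $m$ incidences, so that $P\circ\gamma_Y$ is a point of
$E_m$. Since $E_m$ is closed, $P\circ\gamma\in E_m$ for all
$\gamma\in Y$. Let $\cS$ be the set of these $P$. In case (B), put $m:=0$
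and $\cS:=\cR\cap\cN(Y)$. In both cases Lemma~\ref{lm:Top} yields a cone
$X'\subseteq X$ on which all members of $\cS$ have lower degree. As
$\rho=h$, it satisfies
\begin{equation} \label{eq:Loss}
\dim\cC(X')\geq\dim\cC(X)-3qkdh-m\rho.
\end{equation}
We call the passage from $X$ to $X'$ a {\em round}, of type (A) or (B).

For the outer induction, start with $X=U$ and perform rounds as long as
some polynomial is live. For each of the at most $2^k$ values $\cA$ of
the rule, consider the integer $\sum_{P\in\cA}\deg_XP$. It is at most
$dN$, it never increases, and it is at most $d$ times the number of live
members of $\cA$. So each round multiplies one of these integers, which
was positive, by at most $1-\eps/d$. For a round of type (A), the factor
is at most $1-1/(2d)$. Hence the total number of rounds is at most
\[ 2^k\bigl(1+(d/\eps)\ln(dN)\bigr)\leq R:=2^kd\Lambda/\eps, \]
and likewise at most $2^{k+1}d\Lambda=\kappa/4$ rounds have type (A).

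At the end we have $X=\{0\}$, so $\dim\cC(X)$ has dropped from
$\rho(h+1)$ to $0$. Adding up \eqref{eq:Loss} over all rounds gives
\[ \rho(h+1)\leq 3Rqkdh+\frac{\kappa}{4}\cdot\frac{2h}{\kappa}\cdot\rho, \]
and therefore $\rho\leq 6kdRq$. Finally, $1/\eps$ and $1/\theta$ are at
most $(2d)^{O(k)}\Lambda$, so $R\leq(2d)^{O(k)}\Lambda^2$ and
$q\leq(2d)^{O(k)}\Lambda\log\Lambda$, with absolute implied constants.
Thus $\rho\leq(2d)^{O(k)}\Lambda^3\log\Lambda$.
\end{proof}

\begin{example}
The mechanism behind Lemma~\ref{lm:Step} can be seen in
Example~\ref{ex:Running}. On curves inside the hypersurface
$u+v+\sum_ib_iw_i=0$, the factors $u+\sum_ia_iw_i$ and
$v+\sum_i(b_i-a_i)w_i$ have the same roots. Each $b\in\FF_p^r$ thus
matches the factors of the first term with those of the second. Imposing
several of these hypersurfaces lowers the entropy, provided that each new
$b$ matches factors that did not yet share their roots. In the proof
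below, a weight function selects such a hypersurface. \hfill $\clubsuit$
\end{example}

\begin{proof}[Proof of Lemma~\ref{lm:Step}]
Call a subfamily of $Y$ {\em near} if it has codimension at most
$k(dh+1)$ in $Y$. Suppose that the lemma fails for $Y$. Then no near
subfamily is terminal, and by \eqref{eq:Phi} every near $Y'$ and every
pool $\cR$ satisfy
\begin{equation} \label{eq:Near}
\Phi_\cR(Y)-\Phi_\cR(Y')\leq 2\theta\Lambda M_\cR(Y)
\quad\text{and}\quad M_\cR(Y')\geq M_\cR(Y)/3.
\end{equation}
We will construct a flag and then count incidences to reach a
contradiction.

\medskip
\noindent{\em Step 1: constructing a flag.}
We construct an $X$-flag together with families
$Y=Y_0\supseteq Y_1\supseteq\cdots$ such that $Y_l$ has codimension at
most $l(dh+1)$ in $Y$ and all curves in $Y_l$ lie in $Z_l$. Suppose that
we have reached length $j$. Since the rule is good, $j<k$ and
$\cQ_j:=\cQ(B_1,\ldots,B_j)$ is a pool.

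Let $(A,\tau)$ be a $\cQ_j$-incidence of $Y_j$, and put
$z:=\gamma_{Y_j}(\tau)$. This is a point of $Z_j\cap\VV(A)$ with
coordinates in $\Omega_{Y_j}$. The polynomial $A$ does not vanish on
$Z_j$, so the components of $Z_j\cap\VV(A)$ are prime divisors of $Z_j$.
We call the incidence {\em matched} if there are such a component $D$
containing $z$ and a {\em partner} $C\in\cQ_j\setminus\{A\}$ that
vanishes on $D$ but not on $Z_j$.

If the incidence is not matched, then we can continue with $B_{j+1}:=A$.
Indeed, the constant curve at $z$ is an $\Omega_{Y_j}$-point of
$\{\gamma\in Y_j\mid A\circ\gamma=0\}$. Let $Y_{j+1}$ be a component of
that set containing it. The image of the evaluation map
$Y_{j+1}\times\Aff^1\to X$ is irreducible, so it lies in a component
$Z_{j+1}$ of $Z_j\cap\VV(A)$. This component meets $X$ and contains $z$.
As the incidence is not matched, we obtain an $X$-flag of length $j+1$.

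If more than half of the $\cQ_j$-incidences of $Y_j$ are matched, then we
stop. Otherwise, since $Y_j$ is not terminal, the number of candidates
for $B_{j+1}$ is at least
\begin{equation} \label{eq:Candidates}
\frac{M_{\cQ_j}(Y_j)}{2dh}\geq\frac{|\cQ_j|}{2d\kappa}>0,
\end{equation}
and we continue with the candidate specified in Step 2. As all $X$-flags
have length less than $k$, the construction does stop.

\medskip
\noindent{\em Step 2: choosing among the candidates.}
Suppose that we are choosing $B_l$. A candidate exists, so $l<k$. For an
irreducible closed subset $W$ of codimension two in $Z_{l-1}$, let $b(W)$
be the number of members of $\cQ_{l-1}$ that vanish on $W$ but not on
$Z_{l-1}$. Let $\cR$ be a pool, and let $\tau\in\Omega_Y$ satisfy
$\cR_\tau\neq\emptyset$; this refers to the original family $Y$. Let
$p_{\cR,\tau}(W)$ be the number of ordered pairs $(A,C)$ of distinct
elements of $\cR_\tau$ for which $W$ is a component of
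$Z_{l-1}\cap\VV(A,C)$. For each $B\in\cQ_{l-1}$ not vanishing on
$Z_{l-1}$, define the weight
\[ w_{l,\cR,\tau}(B):=\sum_{W\subseteq\VV(B)}
\frac{p_{\cR,\tau}(W)}{b(W)}. \]
By \eqref{eq:Bezout},
$\sum_Bw_{l,\cR,\tau}(B)\leq\sum_Wp_{\cR,\tau}(W)\leq d^k|\cR_\tau|^2$.
Since $Y$ is not terminal, all $M_\cR(Y)$ are positive, and we find
\[ \sum_B\ \sum_\cR\frac{1}{M_\cR(Y)}\sum_\tau
\frac{w_{l,\cR,\tau}(B)}{|\cR_\tau|}\leq 2^kd^k. \]
We take for $B_l$ a candidate that contributes least to this sum. By
\eqref{eq:Candidates}, every pool $\cR$ then satisfies
\begin{equation} \label{eq:Weight}
\sum_\tau\frac{w_{l,\cR,\tau}(B_l)}{|\cR_\tau|}\leq
\frac{2^{k+1}d^{k+1}\kappa}{|\cQ_{l-1}|}\,M_\cR(Y).
\end{equation}

\medskip
\noindent{\em Step 3: counting matched incidences.}
Say that the construction stops at length $j$. Put $\cR:=\cQ_j$ and
$M:=M_\cR(Y)$. By \eqref{eq:Near}, $Y_j$ has more than $M/6$ matched
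$\cR$-incidences. We will cover these by four classes of size at most
$M/24$ each, which is the desired contradiction.

Choose lifts and major parts for $Y_j\subseteq Y$ as in
\S\ref{ssec:Roots}. For $\tau'\in\Omega_{Y_j}$ with
$\cR_{\tau'}\neq\emptyset$, write $\cS(\tau')$ for the major part and
$z(\tau'):=\gamma_{Y_j}(\tau')$. Call $\tau'$ {\em heavy} if
$|(\cQ_{l-1})_{\tau'}|\geq\eps|\cQ_{l-1}|$ for some
$l\in\{1,\ldots,j\}$. Call $A\in\cS(\tau')$ {\em paired at level $l$} if
$A$ and another member of $\cS(\tau')$ vanish on a common prime divisor
of $Z_l$ that contains $z(\tau')$. Nothing is paired at level $0$,
because distinct members of $\cP$ are coprime.

\smallskip
\noindent{\em Class 1: incidences with $\tau'$ heavy.}
Fix $l$, and let $H$ be the number of $\cR$-incidences of $Y_j$ at those
$\tau'$ that are heavy on account of $l$. Then
\[ \sum_{\tau'}|(\cQ_{l-1})_{\tau'}|\,|\cR_{\tau'}|
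\geq\eps|\cQ_{l-1}|H. \]
So if $H>0$, then for some $P\in\cQ_{l-1}\setminus\cN(Y_j)$ the roots of
$P\circ\gamma_{Y_j}$ carry at least $\eps H$ of the $\cR$-incidences.
Lemma~\ref{lm:Entropy}(2) gives a subfamily of $Y_j$ on which $\Phi_\cR$
is at most $\Phi_\cR(Y)-\Lambda\eps H$. It is near because $j<k$, so
\eqref{eq:Near} yields $H\leq 2\theta M/\eps$. Summing over $l$, we find
that this class has at most $2k\theta M/\eps=M/24$ elements.

\smallskip
\noindent{\em Class 2: incidences $(A,\tau')$ with $\tau'$ not heavy and
$A\in\cS(\tau')$ paired at level $j$.}
To each of these, assign the smallest level $l\geq 1$ at which $A$ is
paired, and a prime divisor $W$ of $Z_l$ that witnesses this. Fix $l$ and
$\tau'$. Let $\tau$ be the lift of $\cS(\tau')$, so that
$\cS(\tau')\subseteq\cR_\tau$, and let $a(W)$ be the number of $A$
assigned to $l$ and $W$. The sums below run over the $W$ with $a(W)>0$.

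Suppose that $A$ is assigned to $W$ and that
$C\in\cS(\tau')\setminus\{A\}$ vanishes on $W$. Then $W$ is a component
of $Z_{l-1}\cap\VV(A,C)$. Otherwise, since $A$ does not vanish on
$Z_{l-1}$, the set $W$ would lie in a prime divisor of $Z_{l-1}$ on which
$A$ and $C$ vanish, and $A$ would be paired at level $l-1$. Each $A$ has
at least $\max\{1,a(W)-1\}$ such $C$, so $p_{\cR,\tau}(W)\geq a(W)^2/2$.
As $B_l$ vanishes on $W$, we obtain
\begin{equation} \label{eq:First}
\sum_W\frac{a(W)^2}{b(W)}\leq 2w_{l,\cR,\tau}(B_l).
\end{equation}

Next, at most $2\eps|\cQ_{l-1}|$ members of $\cQ_{l-1}$ vanish at
$z(\tau')$, because $\tau'$ is not heavy and $Y_j$ is not terminal. They
include all of $\cS(\tau')$, so there are at most $2\eps|\cQ_{l-1}|$
varieties $W$. Apart from $B_l$, a polynomial counted by $b(W)$ does not
vanish on $Z_l$, by the definition of a flag. Such a polynomial vanishes
at $z(\tau')$, and by \eqref{eq:Bezout} it is counted for at most $d^k$
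of the $W$. Hence
\begin{equation} \label{eq:Second}
\sum_Wb(W)\leq(1+d^k)\cdot 2\eps|\cQ_{l-1}|\leq 4d^k\eps|\cQ_{l-1}|.
\end{equation}
By \eqref{eq:First}, \eqref{eq:Second} and the Cauchy-Schwarz inequality,
\[ \sum_Wa(W)\leq
\bigl(8d^k\eps|\cQ_{l-1}|\,w_{l,\cR,\tau}(B_l)\bigr)^{1/2}. \]

Now sum over $\tau'$, noting that distinct $\tau'$ give distinct $\tau$.
Using Cauchy-Schwarz again, and then $\sum_\tau|\cR_\tau|=M$ and
\eqref{eq:Weight}, we see that the number of incidences assigned to level
$l$ is at most
\[ \Bigl(8d^k\eps|\cQ_{l-1}|\cdot M\cdot
\sum_\tau\frac{w_{l,\cR,\tau}(B_l)}{|\cR_\tau|}\Bigr)^{1/2}
\leq\bigl(2^{k+4}d^{2k+1}\kappa\eps\bigr)^{1/2}M=\frac{M}{32k}. \]
There are fewer than $k$ levels, so this class has at most $M/24$
elements.

\smallskip
Before defining the last two classes, consider a matched incidence
$(A,\tau')$ such that $A\in\cS(\tau')$ is not paired at level $j$. Choose
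a divisor $D$ and a partner $C$ as in Step 1. Then $A$ is the only member
of $\cS(\tau')$ that vanishes on $D$, so $A$ is determined by $\tau'$ and
$D$. Since $C\in\cR$ vanishes at $z(\tau')$ and is not in $\cS(\tau')$,
either $(C,\tau')$ is a minor incidence or $C\in\cN(Y_j)$. So the next
two classes contain all matched incidences not yet counted.

\smallskip
\noindent{\em Class 3: minor incidences, and incidences as above with
$(C,\tau')$ minor.}
By Lemma~\ref{lm:Entropy}(1) and \eqref{eq:Near}, there are at most
$2\theta\Lambda M$ minor incidences. By \eqref{eq:Bezout}, each minor
incidence $(C,\tau')$ allows at most $d^k$ choices of $D$. So this class
has at most $(1+d^k)\cdot 2\theta\Lambda M\leq M/24$ elements.

\smallskip
\noindent{\em Class 4: incidences as above with $C\in\cN(Y_j)$.}
As $Y_j$ is not terminal, there are at most $\eps|\cR|$ choices of $C$,
and each allows at most $d^k$ choices of $D$. If $D$ occurs, then some
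$A\notin\cN(Y_j)$ vanishes on it, so at most $dh$ values $\tau'$ have
$z(\tau')\in D$. As $Y$ is not terminal, $h|\cR|\leq\kappa M$. So this
class has at most $d^{k+1}\eps h|\cR|\leq d^{k+1}\eps\kappa M\leq M/24$
elements, and the proof is complete.
\end{proof}

\subsection{Comments on the proof} \label{ssec:Comments}

Our outer induction resembles the method of \cite{Draisma}. There, a
polynomial functor is shifted by a constant space, which creates terms of
lower degree but preserves the top-degree part \cite[\S 2.4]{Draisma}.
A piece of that part is then eliminated, and induction takes over.
Lemma~\ref{lm:Top} is analogous to this step: it turns information
about curves in special position into a drop in degree at the general
point. Draisma eliminates by means of directional derivatives. We use
dimension counts instead, so questions of separability never arise.

Lowering the degrees of a fixed fraction of the polynomials at a time is
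also the strategy of \cite{OS,GOS}. Those papers build on the small
subalgebras of Ananyan-Hochster \cite{AH}, whose size grows very quickly
with each repetition. We need a number of rounds that grows with $s$, so
the costs of the rounds have to add up. This is achieved by measuring a
cone by the dimension of its space of curves. Counting the coefficients
of polynomial curves is familiar from the proof of Tsen's theorem; see
\cite{Lang}.

Eliminating the terms of an identity one factor at a time, as in
Lemma~\ref{lm:Rule}, comes from the linear case \cite{KS,SS}. So does the
principle that independent matchings among the factors can be imposed
only logarithmically often \cite{DS,SS}. For linear forms, independence
is a matter of linear algebra. Here its role is played by the weights in
Step 2 and the estimate for Class 2.

\subsection{An open problem}

The exponential dependence on $k$ enters through the number of pools and
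through the B\'ezout bound \eqref{eq:Bezout}. We do not know how to avoid
the latter. What remains of the conjecture in positive characteristic is
the first half of the following question.

\begin{question}
Is the rank of a simple and minimal $(k,s,d)$-identity in positive
characteristic bounded by a polynomial in $k$, $d$ and $\log s$ jointly?
For fixed $k$ and $d$, is it $O(\log s)$?
\end{question}

For $d=1$, both answers are positive by \cite{SS}.

\end{document}
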